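# Localization and the Lévy–Gromov inequality without non-branching or reversibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a needle decomposition theorem for every CD(K,N) space with 2 ≤ N < ∞. Geodesics may branch, the distance need not be symmetric, and the reduced condition CD\*(K,N) suffices. The sharp Lévy–Gromov–Milman, p-spectral gap, Sobolev and logarithmic Sobolev inequalities follow in all these spaces. The constants do not depend on the reversibility, which for the isoperimetric inequality is new even on smooth Finsler manifolds. The needles are constructed by a fixed point argument, and their curvature bound comes from a maximum principle.

## 1. Introduction

### 1.1. Setting

We use the framework of Kristály and Zhao [KZ]. The function $d:X\times X\to[0,\infty)$ satisfies the triangle inequality and vanishes exactly on the diagonal. It need not be symmetric, and $X$ carries the topology of $d(x,y)+d(y,x)$. We assume:

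- closed forward balls $\{d(o,\cdot)\le r\}$ are compact, and $d(x,y)/d(y,x)$ is bounded on each of them;
- every ordered pair of points is joined by a minimizing geodesic;
- $m$ is a locally finite Borel measure with full support.

Let $\sin_k,\cos_k$ solve $y''+ky=0$ with initial data $(0,1)$ and $(1,0)$. Put $\sigma^{(t)}(\theta)=\sin_{K/N}(t\theta)/\sin_{K/N}(\theta)$, with $\sigma^{(t)}(0)=t$ and $\sigma^{(t)}(\theta)=\infty$ if $K\theta^2\ge N\pi^2$. An *optimal plan* is a probability measure on constant speed geodesics $[0,1]\to X$ whose endpoints are optimally coupled for the cost $d^2$.

Our only curvature assumption is the following part of the condition CD\*(K,N) of [BS]. For all compactly supported probability measures $\mu_i=\rho_i m$, $i=0,1$, and all $t\in(0,1)$, some optimal plan $\Pi$ from $\mu_0$ to $\mu_1$ satisfies

$$
\int\rho_t^{1-1/N}dm\ \ge\int\Big[\sigma^{(1-t)}(d(\gamma_0,\gamma_1))\rho_0(\gamma_0)^{-1/N}+\sigma^{(t)}(d(\gamma_0,\gamma_1))\rho_1(\gamma_1)^{-1/N}\Big]d\Pi. \tag{1.1}
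$$

Here $\rho_t m$ is the absolutely continuous part of the law $\mu_t$ of $\gamma_t$. After restriction to the support of $m$, this covers the CD(K,N) spaces of Lott–Villani and Sturm [LV1, S, V] and the irreversible weak CD(K,N) spaces of [KZ].

### 1.2. Previous results

Localization reduces an inequality on $X$ to inequalities on weighted intervals. It comes from convex geometry (see [LS]). Klartag [Kl] extended it to Riemannian manifolds using $L^1$ optimal transport. The strongest results of this kind have had two restrictions.

*Non-branching.* Cavalletti and Mondino [CM1, CM2] proved localization, the Lévy–Gromov inequality in Milman's sharp form [Mi], and sharp functional inequalities in *essentially non-branching* spaces. Under that hypothesis they answered Open Problems 21.6 and 21.11 of [V]. The hypothesis is not stable under measured Gromov–Hausdorff convergence, and CD spaces can branch heavily [O1, Ma].

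Without it, the known sharp results include the Lichnerowicz inequality [LV2, KZ] and the isoperimetric inequality for CD(0,N) spaces with Euclidean volume growth [BK]. The sharp Sobolev inequality for $K>0$ is recorded in [FV] as known only for essentially non-branching spaces.

*Reversibility.* Ohta [O2] proved localization on smooth irreversible Finsler manifolds, but his isoperimetric bound is the model profile divided by the reversibility constant. On smooth manifolds this loss has been removed in other inequalities, such as the Gaussian isoperimetric inequality [O3] and Sobolev inequalities under Euclidean volume growth [Kr].

We remove both restrictions.

### 1.3. Results

A function $u$ is *1-Lipschitz* if $u(y)-u(x)\le d(x,y)$. A *$u$-ray* is a curve $\gamma:I\to X$, defined on a nondegenerate compact interval, with $u(\gamma(s))=s$ and $d(\gamma(s),\gamma(s'))=s'-s$ for $s\le s'$. A *CD(K,N) density* on $I$ is a continuous $h\ge0$ such that $y=h^{1/(N-1)}$ satisfies $y''+\frac K{N-1}y\le0$ in the sense of distributions.

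**Theorem A.** *Assume (1.1), with $K\in\mathbb R$ and $2\le N<\infty$. Let $f\in L^1(m)$ be a Borel function with compact support and $\int f\,dm=0$. Then there are a 1-Lipschitz function $u$ and a σ-finite measure $Q$ on the space of probability measures on $X$ such that*

$$m=\int\nu\,dQ(\nu),$$

*and $Q$-almost every $\nu$ has one of two forms:*

1. *$\nu=\delta_x$ with $f(x)=0$;*
2. *$\nu=\gamma_\#(h\,ds)$, where $\gamma:[s_0,s_1]\to X$ is a $u$-ray, $h$ is a CD(K,N) density, and the flux $\Phi(s)=-\int_{s_0}^s(f\circ\gamma)\,h$ satisfies*

$$\Phi(s_1)=0\qquad\text{and}\qquad\Phi\ge0\ \text{ on }[s_0,s_1].$$

The identity $\Phi(s_1)=0$ is the usual balance condition $\int f\,d\nu=0$. The inequality $\Phi\ge0$ is what will eliminate the reversibility constant.

Write $A^r=\{y:\inf_{x\in A}d(x,y)<r\}$ and

$$m^+(A)=\liminf_{r\downarrow0}\frac{m(A^r)-m(A)}r,\qquad |\nabla^-g|(x)=\limsup_{y\to x}\frac{(g(x)-g(y))_+}{d(x,y)} .$$

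Let $\mathcal I_{K,N,D}$ be Milman's model profile [Mi], and let $\lambda^{1,p}_{K,N,D}$ be the model $p$-spectral gap of [CM2].

**Theorem B.** *Assume (1.1), with $K\in\mathbb R$ and $2\le N<\infty$. In (i)–(iii) assume also that $m(X)=1$ and $\operatorname{diam}X\le D<\infty$, and let $g$ be Lipschitz.*

*(i) Every Borel set $A$ satisfies $m^+(A)\ge\mathcal I_{K,N,D}(m(A))$.*

*(ii) If $1<p<\infty$ and $\int|g|^{p-2}g\,dm=0$, then $\lambda^{1,p}_{K,N,D}\int|g|^pdm\le\int|\nabla^-g|^pdm$.*

*(iii) If $K>0$ and $\int g^2dm=1$, then*

$$\int g^2\log g^2\,dm\le\frac{2(N-1)}{KN}\int|\nabla^-g|^2dm .$$

*If $K>0$, $N>2$ and $2<p\le\frac{2N}{N-2}$, then*

$$\|g\|_p^2\le\|g\|_2^2+\frac{(p-2)(N-1)}{KN}\int|\nabla^-g|^2dm .$$

*(iv) Let $A_0,A_1$ be compact sets of positive measure, and let $A_t$ be the set of $t$-intermediate points of geodesics from $A_0$ to $A_1$. Let $\Theta$ be the minimum of $d$ on $A_0\times A_1$ if $K\ge0$, and its maximum if $K<0$. Then*

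$$m(A_t)^{1/N}\ge\tau^{(1-t)}m(A_0)^{1/N}+\tau^{(t)}m(A_1)^{1/N},\qquad \tau^{(t)}=t^{1/N}\Big(\frac{\sin_{K/(N-1)}(t\Theta)}{\sin_{K/(N-1)}(\Theta)}\Big)^{1-1/N}.$$

The constants are sharp already on weighted Riemannian manifolds. Part (iv) says that the *reduced* condition implies the sharp Brunn–Minkowski inequality without non-branching.

We do not claim that distinct needles are disjoint, and the applications do not need this. The cases $N<2$ and $N=\infty$ are not treated.

### 1.4. Idea of the proof

When geodesics branch, the transport rays do not partition the space, so there is no disintegration to work with. We cut $X$ into thin slabs between level sets of a Kantorovich potential and put a price on each point. Discrete needles follow the cheapest paths through the slabs. Kakutani's theorem gives prices at which the needles use up $m$ exactly.

The rules are designed so that a needle can violate concavity only where the price is maximal. A geodesic that bypassed this set would be a cheaper path. The set therefore contains all the relevant midpoints, and a Brunn–Minkowski inequality shows that it is too large for the needles to fill. This rules out the violation.

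## 2. Interpolation with bounded density

Geodesics between two compact sets form a compact family, and one can choose a geodesic as a Borel function of its endpoints. We use these facts and the gluing lemma freely.

The first lemma is due to Rajala [R] for symmetric distances. We adapt his argument.

**Lemma 2.1.** *Let $\mu_0,\mu_1$ be compactly supported probability measures with $a_i\mu_i\le m$, where $a_i\ge0$. Let $t\in(0,1)$ and $a\ge0$. Suppose that*

$$\sigma^{(1-t)}(d(x,y))\,a_0^{1/N}+\sigma^{(t)}(d(x,y))\,a_1^{1/N}\ge a^{1/N}$$

*almost everywhere for every optimal coupling (with $0\cdot\infty=0$). Then some optimal plan satisfies $a\mu_t\le m$.*

*Proof.* Assume $a>0$. First, some optimal plan has $\int\rho_t^{1-1/N}dm\ge a^{1/N}$. If both $a_i$ are positive, this follows from (1.1). If $a_i=0$, approximate $\mu_i$ weakly by absolutely continuous measures supported in a fixed compact set. We can pass to the limit because $\int\rho_t^{1-1/N}dm$ is upper semicontinuous and $\sigma$ is lower semicontinuous. By Hölder's inequality this plan satisfies

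$$m\{\rho_t>0\}\ge a. \tag{2.1}$$

Now minimize the excess mass $(\mu_t-m/a)_+(X)$, which is lower semicontinuous, over all optimal plans. Suppose that the minimum $e$ is positive. Let $S$ be the supremum of $m\{\rho_t>1/a\}$ over all minimizers, and choose a minimizer $\Pi$ with $m\{\rho_t>1/a\}>S-ae$.

Let $E$ be the union of $\{\rho_t>1/a+\delta\}$ and an $m$-null set carrying the singular part of $\mu_t$. For small $\delta>0$ we have $\alpha:=\mu_t(E)>S/a$. Let $\Pi'$ be the restriction of $\Pi$ to $\{\gamma_t\in E\}$.

Any optimal coupling of the endpoint marginals of $\Pi'$ is part of an optimal coupling of $\mu_0,\mu_1$. So (2.1) applies to the normalized marginals, with constants $\alpha a_i$ and $\alpha a$. It gives a plan $\Pi''$ with the same endpoint marginals and cost as $\Pi'$, whose density $\rho_t''$ satisfies $m\{\rho''_t>0\}\ge\alpha a>S$.

For small $s>0$ the plan $\Pi-s\Pi'+s\Pi''$ is optimal. Subtracting $s\Pi'$ lowers the excess by exactly $s\alpha$. Adding $s\Pi''$ raises it by at most $s\alpha$, with equality only if the density is already at least $1/a$ almost everywhere on $\{\rho''_t>0\}$. By minimality, equality holds. The new plan is then a minimizer whose density exceeds $1/a$ on a set of measure greater than $S$, a contradiction. ∎

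Let $\psi$ be 1-Lipschitz. Write $x\preceq y$ if $\psi(y)-\psi(x)=d(x,y)$. This is a closed partial order. For finite measures, write $\mu\preceq\nu$ if they have a coupling concentrated on $\{x\preceq y\}$. This relation is transitive and is preserved by mixtures and weak limits.

We use the following standard observation (cf. [CM1]).

**(M)** Suppose that $\max_{\operatorname{supp}\mu_0}\psi\le\min_{\operatorname{supp}\mu_1}\psi$. Suppose also that $\mu_0,\mu_1$ have an ordered coupling under which $(\psi(x),\psi(y))$ is monotonically coupled. Then every optimal coupling is ordered and gives $(\psi(x),\psi(y))$ this same law.

Indeed, $d(x,y)^2\ge(\psi(y)-\psi(x))^2$ on the product of the supports, and on $\mathbb R$ the monotone coupling is the unique minimizer of the quadratic cost. In this situation every optimal plan satisfies $\gamma_0\preceq\gamma_t\preceq\gamma_1$, and $\psi(\gamma_t)$ is affine in $t$.

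**Lemma 2.2.** *There are $\theta_0,C>0$, depending only on $K,N$, with the following property. Let $\mu\preceq\nu$ be probability measures with compact supports in $\{-\theta_0\le\psi<0\}$ and $\{\psi=0\}$ respectively, and let $a\mu\le m$. Then there is a random $\psi$-ray $\gamma:[r,0]\to X$, with $r$ random, such that $\gamma(r)\sim\mu$, $\gamma(0)\sim\nu$, and*

$$a\cdot\operatorname{law}\big(\gamma(e^{-\tau}r)\big)\le e^{C\tau}m\qquad\text{for all }\tau\ge0 .$$

*The time-reversed statement also holds.*

*Proof.* Choose $\theta_0,C$ with $e^{-Ct}\le\sigma^{(1-t)}(\theta)^N<\infty$ for $t\le\frac12$ and $\theta\le\theta_0$. Apply Lemma 2.1 and (M) with $t=1/l$, $\mu_1=\nu$ and $a_1=0$. Do this $l^2$ times, starting from $\mu$ and then from the previous interpolant. Gluing gives a random chain $x_0\preceq\dots\preceq x_{l^2}\preceq y$ with $x_0\sim\mu$, $y\sim\nu$, and

$$\psi(x_i)=(1-1/l)^i\psi(x_0),\qquad a\cdot\operatorname{law}(x_i)\le e^{Ci/l}m .$$

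Joining consecutive points by geodesics produces a ray. Take a subsequential limit in law as $l\to\infty$, using $i=\lfloor\tau l\rfloor$. The reversed statement is proved in the same way with $a_0=0$. ∎

## 3. A sharp inequality for thin slabs

In Sections 3–5, $\varepsilon>0$ is small in terms of $K$ and $N$. Put

$$q=N-1+\varepsilon,\qquad k=\frac{K-\sqrt\varepsilon}{q},\qquad\lambda=\cos_k(\varepsilon)^{-q},\qquad M(a,b)=\Big(\frac{a^{1/q}+b^{1/q}}2\Big)^q .$$

The function $M$ is 1-homogeneous. Since $q>1$, its partial derivative $\partial_1M$ is strictly increasing in $b/a$, and $\partial_2M$ is strictly decreasing in $b/a$. This is where $N\ge2$ is used.

Our discrete concavity condition is

$$h_j\ge\lambda M(h_{j-1},h_{j+1}). \tag{3.1}$$

Suppose that nonnegative numbers $h_j$ on a grid of step $\varepsilon$ satisfy (3.1) at all interior indices. Interpolate $y_j=h_j^{1/q}$ between grid points by solutions of $y''+ky=0$. The derivative jumps by $(y_{j-1}+y_{j+1}-2\cos_k(\varepsilon)y_j)/\sin_k(\varepsilon)\le0$. Hence the interpolant satisfies

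$$y\ge0,\qquad y''+ky\le0. \tag{3.2}$$

We have $\lambda=1+\frac12(K-\sqrt\varepsilon)\varepsilon^2+O(\varepsilon^4)$ and $\cos_{K/N}(\varepsilon)^{-N}=1+\frac12K\varepsilon^2+O(\varepsilon^4)$. We may therefore fix $\Lambda$ with

$$\lambda<\Lambda<\cos_{K/N}(\varepsilon)^{-N}.$$

**Lemma 3.1.** *There is $\kappa_0=\kappa_0(\varepsilon,K,N)>0$ such that the following holds for $0<\kappa<\kappa_0$ and every 1-Lipschitz $\psi$. Let $\mu_-\preceq\mu_+$ be finite measures with compact supports in $\{|\psi+\varepsilon|\le\kappa+\kappa^2\}$ and $\{|\psi-\varepsilon|\le\kappa+\kappa^2\}$ respectively. Suppose that $a_\pm\mu_\pm\le m$, with $a_\pm\ge0$. Then there is a measure $\mu$ on $\{|\psi|\le\kappa-2\kappa^2\}$ with*

$$\mu_-\preceq\mu\preceq\mu_+,\qquad\Lambda M(a_-,a_+)\,\mu\le m .$$

*Proof.* We may assume that the masses equal 1 and that $a_-+a_+>0$. Below, $o(1)$ refers to $\kappa\to0$ with $\varepsilon$ fixed, uniformly in all other data.

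Stopping the geodesics of an ordered coupling at level 0 gives a measure $\nu$ on $\{\psi=0\}$ with $\mu_-\preceq\nu\preceq\mu_+$. Apply Lemma 2.2 on both sides of $\nu$ and glue. We get a random ray $\gamma$ from $\mu_-$ to $\mu_+$, starting at a random level $r$.

Let $J\subset[-\varepsilon+2\kappa,-\varepsilon+6\kappa]$ be an interval. Substitute $s=e^{-\tau}r$. For $s\in J$ we have $|ds|\le\varepsilon\,d\tau$ and $0\le\tau\le\tau_1$, where $\tau_1=o(1)$. Hence

$$a_-\int_J\operatorname{law}(\gamma(s))\,ds\le\varepsilon e^{C\tau_1}\Big(\int_0^{\tau_1}\mathbf 1_{\{|e^\tau\psi+\varepsilon|\le\kappa+\kappa^2\}}d\tau\Big)m\le(1+o(1))\,2\kappa\,m. \tag{3.3}$$

The last step holds because, at each point, the inner integral is at most $\log\frac{\varepsilon+\kappa+\kappa^2}{\varepsilon-\kappa-\kappa^2}$. The same estimate holds near level $\varepsilon$ with $a_+$.

As in [CM1], we gain one dimension by optimizing the widths of two windows. Put $\Sigma=a_-^{1/(N-1)}+a_+^{1/(N-1)}$ and $\ell_\pm=2a_\pm^{1/(N-1)}/\Sigma$, so that $\ell_-+\ell_+=2$. Let $\xi$ be uniform on $[-\kappa+2\kappa^2,\kappa-2\kappa^2]$ and independent of $\gamma$. Let $\nu_\pm$ be the law of

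$$\gamma\big(\pm(\varepsilon-4\kappa)+\ell_\pm\xi\big).$$

Then $\mu_-\preceq\nu_-\preceq\nu_+\preceq\mu_+$, and (3.3) gives $(1-o(1))\ell_\pm a_\pm\nu_\pm\le m$.

Observation (M) applies to $\nu_-,\nu_+$. The transport distances are $2\varepsilon+O(\kappa)$, and the level of the midpoint has the law of $\xi$. Lemma 2.1 gives a midpoint $\mu$ with $a\mu\le m$, where

$$a=(1-o(1))\Big(\frac{(\ell_-a_-)^{1/N}+(\ell_+a_+)^{1/N}}{2\cos_{K/N}\varepsilon}\Big)^N=(1-o(1))\cos_{K/N}(\varepsilon)^{-N}\Big(\frac\Sigma2\Big)^{N-1}.$$

Finally, $(\Sigma/2)^{N-1}\ge M(a_-,a_+)$ by the power mean inequality. ∎

We need a version in which the weights $a_\pm$ vary from pair to pair.

**Lemma 3.2.** *Let $\kappa<\kappa_0$, and let $A\subset\{|\psi+\varepsilon|\le\kappa+\kappa^2\}$ and $B\subset\{|\psi-\varepsilon|\le\kappa+\kappa^2\}$ be compact. Let $\omega$ be a finite measure on $\{(x,y,a_-,a_+)\in A\times B\times[0,1]^2:x\preceq y\}$ with*

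$$\int a_-\delta_x\,d\omega\le m,\qquad\int a_+\delta_y\,d\omega\le m. \tag{3.4}$$

*Let $[A,B]$ be the set of points $z$ with $|\psi(z)|\le\kappa-2\kappa^2$ and $x\preceq z\preceq y$ for some $x\in A$, $y\in B$. Then*

$$m([A,B])\ge\Lambda\int M(a_-,a_+)\,d\omega .$$

*Proof.* By homogeneity we may normalize $(a_-,a_+)=(1-\theta,\theta)$ with $\theta\in[0,1]$. The normalized measures satisfying (3.4) form a weakly compact set. So we may assume that $\omega$ maximizes $\int M\,d\omega$.

Partition $[0,1]$ into consecutive intervals $J_1,\dots,J_l$ of equal length, $l\ge2$, with all but the last open on the right. Let $\omega_i$ be the restriction of $\omega$ to $\{\theta\in J_i\}$, and let $\mu_i^-,\mu_i^+$ be its $x$- and $y$-marginals. Put $M_i=M(1-\sup J_i,\inf J_i)>0$. Lemma 3.1 gives measures $\mu_i$ on $[A,B]$ with

$$\mu_i^-\preceq\mu_i\preceq\mu_i^+,\qquad\Lambda M_i\mu_i\le m .$$

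We claim that the $\mu_i$ are mutually singular. Suppose that $\zeta=\mu_i\wedge\mu_j\ne0$ for some $i<j$. Restricting the ordered couplings gives $\zeta^-\le\mu_i^-$ and $\zeta^+\le\mu_j^+$ with $\zeta^-\preceq\zeta\preceq\zeta^+$. Choose $\omega'\le\omega_i$ with $x$-marginal $\zeta^-$, and $\omega''\le\omega_j$ with $y$-marginal $\zeta^+$. Put $\theta_*=\sup J_i\in(0,1)$.

For small $s>0$, make three changes:

- decrease $a_-$ by $s(1-\theta_*)$ on $\omega'$;
- decrease $a_+$ by $s\theta_*$ on $\omega''$;
- add an ordered coupling of $\zeta^-$ and $\zeta^+$ with weights $s(1-\theta_*,\theta_*)$.

Both left sides of (3.4) are unchanged. Write $M^{(e)}(\theta)=\partial_eM(1-\theta,\theta)$ for $e=1,2$. By Euler's identity, the derivative of $\int M$ at $s=0$ is

$$(1-\theta_*)\int\big[M^{(1)}(\theta_*)-M^{(1)}(\theta)\big]d\omega'+\theta_*\int\big[M^{(2)}(\theta_*)-M^{(2)}(\theta)\big]d\omega''.$$

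This is positive, since $\theta<\theta_*$ on $\omega'$ and $\theta\ge\theta_*$ on $\omega''$. That contradicts maximality and proves the claim.

It follows that $m([A,B])\ge\Lambda\sum_iM_i\,\omega\{\theta\in J_i\}$. Let $l\to\infty$. ∎

**Lemma 3.3.** *If $K>0$, then $\operatorname{diam}X\le D_*:=\pi\sqrt{(N-1)/K}$.*

*Proof.* Fix $o\ne o'$. Put $\psi=d(o,\cdot)$ and $n=\lfloor d(o,o')/\varepsilon\rfloor$, and take $\kappa<\kappa_0$. Consider probability measures $\mu_1\preceq\dots\preceq\mu_n$, with $\mu_j$ supported in the compact set $\{|\psi-j\varepsilon|\le\kappa\}$, together with numbers $h_j\ge0$ such that $h_j\mu_j\le m$.

By compactness, $\sum h_j$ attains a maximum. The maximum is positive: take $\mu_n$ proportional to $m$ on its slab, move it along geodesics from $o$, and put $h_j=0$ for $j<n$. By Lemma 3.1, a maximizer satisfies (3.1) for $1<j<n$. So (3.2) has a nonzero solution on an interval of length $(n-1)\varepsilon$. Sturm comparison gives $(n-1)\varepsilon\le\pi/\sqrt k$. Let $\varepsilon\to0$. ∎

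## 4. An equilibrium of discrete needles

### 4.1. Notation

Let $f$ be as in Theorem A. We may assume that $f$ is not zero almost everywhere. Kantorovich duality for the cost $d$ ([V, Theorem 5.10], [KZ, Appendix C]) gives a 1-Lipschitz $u$ whose order satisfies

$$f_-m\preceq f_+m. \tag{4.1}$$

Replace $u$ by $\min_{x\in\operatorname{supp}f}(u(x)+d(x,\cdot))$. This does not change $u$ on $\operatorname{supp}f$, and it makes the sublevel sets of $u$ compact. Normalize $\min u=0$. Fix $T>\max_{\operatorname{supp}f}u$ and put $Y=\{u<T\}$. Unless stated otherwise, $\preceq$ now refers to $u$.

For a large integer $n$, choose the following in order:

- $\varepsilon=T/n$;
- an integer $L\ge2$ with $\kappa:=\varepsilon/(2L)<\kappa_0$;
- $g\in C_c(X)$ with $\|g-f\|_{L^1(m)}\le\varepsilon$, and $G=\max|g|$;
- $\eta>0$ with $n\eta\le1$ and $n\eta G\le\varepsilon$.

Fix an *offset* $i\in\{0,\dots,L-1\}$. Put $t_j=j\varepsilon+(2i+1)\kappa$. For $0\le j<n$ define

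$$m_j=m|_{\{t_j-\kappa\le u<t_j+\kappa\}},\qquad S_j=\operatorname{supp}m_j,\qquad S=\bigcup_jS_j .$$

The sets $S_j$ are compact and disjoint, and $S_j\supset\{|u-t_j|<\kappa\}$. Summing $m_j$ over all $j$ and all offsets gives $m|_Y$. Define the step cost

$$c(x,y)=\kappa^{-2}\big(d(x,y)-u(y)+u(x)\big)\ge0 .$$

A *path* is a sequence $(z_a,\dots,z_b)$ with $a\le b$ and $z_j\in S_j$. A *loading* of it consists of masses $h_a,\dots,h_b\ge0$ with sum 1, and fluxes $\Phi_{a-1},\dots,\Phi_b\in[0,G]$, such that

$$\Phi_j=\Phi_{j-1}-g(z_j)h_j .$$

Put $h_j=0$ for $j\notin[a,b]$. Write

$$\widehat\Phi_j=\min(\Phi_{j-1},\Phi_j),\qquad \widehat h_j=\lambda M(h_{j-1},h_{j+1}).$$

Thus $\widehat\Phi_j$ is the flux that passes through $z_j$, and (3.1) reads $h_j\ge\widehat h_j$. Loaded paths form a compact space.

### 4.2. Loading one path

Given numbers $p_j\in[-2,1]$, call a loading *admissible* if, for $a\le j\le b$:

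- **(L1)** $p_j>-\eta$ implies $h_j\le(1-(p_j)_+)\widehat h_j$;
- **(L2)** $\widehat\Phi_j>0$ implies $p_j\ge-\eta$;
- **(L3)** $\widehat\Phi_j>0$ and $p_j<0$ imply $h_j\ge\widehat h_j$.

Each hypothesis is an open condition and each conclusion is closed. So admissibility is a closed condition on $(p,h,\Phi)$.

**Lemma 4.1.** *If $p_j\le-\eta$ for some $j$, then an admissible loading exists.*

*Proof.* There are numbers $B_j\ge1$, for $a-1\le j\le b+1$, with $\lambda M(B_{j-1},B_{j+1})\le B_j$ for $a\le j\le b$. If $K\le0$, take $B_j=1$. If $K>0$, take a large multiple of $\cos_k(t_j-D_*/2)^q$. The cosine is positive by Lemma 3.3, because $\pi/\sqrt k-D_*>4\varepsilon$ for small $\varepsilon$.

Call $j$ *marked* if $p_j\le-\eta$, and write $g_j=g(z_j)$. The problem is invariant under reversing the indices and changing the sign of all $g_j$. So we may assume that some marked index has $g_j\le0$. Let $\alpha$ be the last such index.

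Suppose first that there is a next marked index $\beta$. Then $g_\beta>0$. We set $h_j=0$ outside $[\alpha,\beta]$ and $\Phi_j=0$ for $j<\alpha$. Write $[x]_0^1$ for the truncation of $x$ to $[0,1]$, and put $\chi_j=[j+1-\xi]_0^1$. Define a continuous map $(h,\xi)\mapsto(h',\xi')$ of $\prod_{j=\alpha}^\beta[0,B_j]\times[\alpha-1,\beta]$ into itself, as follows.

- Put $h'_\alpha=\chi_\alpha$ and $h'_\beta=[\xi-\alpha+1]_0^1$.
- Put $\Phi'_{\alpha-1}=0$ and $\Phi'_j=\Phi'_{j-1}-g_jh'_j$.
- Successively for $\alpha<j<\beta$, let $h'_j$ be the largest number in $[0,\chi_j(1-(p_j)_+)\widehat h_j]$ for which $\Phi'_j\ge0$.
- Let $\xi'$ be the truncation of $\xi+\Phi'_\beta$ to $[\alpha-1,\beta]$.

Take a fixed point, by Brouwer's theorem. If $\xi=\beta$, then $\Phi_\beta=-g_\beta<0$, which is impossible at a fixed point. If $\xi=\alpha-1$, then $h_\beta=0$ and so $\Phi_\beta\ge0$. Hence $\Phi_\beta=0$ at every fixed point, and we put $\Phi_j=0$ for $j>\beta$.

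We have $\max(h_\alpha,h_\beta)=1$, and (L1) holds by construction. Suppose that $\widehat\Phi_j>0$. Then $\alpha<j<\beta$, so $j$ is unmarked. Moreover $\chi_j=1$, since otherwise all earlier masses vanish and $\Phi_{j-1}=0$. Since also $\Phi_j>0$, we get $h_j=(1-(p_j)_+)\widehat h_j$. This proves (L2) and (L3).

If there is no marked index after $\alpha$, freeze $\xi=\alpha$ and use the same rule for $h'_j$ for all $\alpha<j\le b$. A fixed point again satisfies (L1)–(L3), with $\Phi_b\ge0$.

Finally, normalize so that $\sum h_j=1$. Since one of the fluxes vanishes, all of them are at most $G$. ∎

### 4.3. The equilibrium

**Proposition 4.2.** *There are continuous functions $w^\pm:S\to[-1,0]$ with $\varphi:=w^+-w^-\le0$, and a finite measure $P$ on loaded paths, with the following properties.*

*(a) $\int h_j\delta_{z_j}\,dP=m_j$ for every $j$.*

*(b) $w^-(y)\le w^+(x)+c(x,y)$ for $x\in S_j$ and $y\in S_{j+1}$. Call $(x,y)$ **tight** when equality holds.*

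*(c) On $P$-almost every path, all consecutive pairs are tight, $w^-(z_a)=0$ and $w^+(z_b)=-1$. Moreover, the loading is admissible for $p_j=\varphi(z_j)$.*

*Proof.* We first replace each $m_j$ by a measure of the same mass with finite support $V_j\subset S_j$. Let $\bar m$ be the sum of these measures and $V=\bigcup V_j$. The argument follows the classical existence proof for market equilibria [D].

For $p\in[-2,1]^V$ put $\varphi=\min(p,0)$. The cost of a path in $V$ is

$$1+\sum_{j=a}^b\varphi(z_j)+\sum_{j=a}^{b-1}c(z_j,z_{j+1}).$$

Let $C(p)$ be the least cost. A path of nonpositive cost has a vertex with $p\le-\eta$, since $n\eta\le1$.

When $C(p)\le0$, let $\mathcal H(p)$ be the convex hull of the measures $\sum h_j\delta_{z_j}$ given by least-cost paths with loadings admissible for $p_j=p(z_j)$. It is nonempty by Lemma 4.1, and $\mathcal H$ has closed graph. With $R=\bar m(V)+1$, put

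$$\mathcal D(p)=\begin{cases}R\,\mathcal H(p)&\text{if }C(p)<0,\\ [0,R]\cdot\mathcal H(p)&\text{if }C(p)=0,\\ \{0\}&\text{if }C(p)>0.\end{cases}$$

This correspondence has closed graph and nonempty convex values in the set of measures on $V$ of mass at most $R$. Kakutani's theorem gives $p$ and $\ell\in\mathcal D(p)$ such that $p$ maximizes $\sum_zp'(z)(\ell(z)-\bar m(z))$ over $p'\in[-2,1]^V$.

If $\ell(z)>\bar m(z)$, then $p(z)=1$, and (L1) gives $\ell(z)=0$, which is absurd. Hence $\ell\le\bar m$. In particular $\ell(V)<R$, so $C(p)\ge0$. One-point paths now show that $p\ge-1$. But $\ell(z)<\bar m(z)$ would force $p(z)=-2$. Therefore $\ell=\bar m$ and $C(p)=0$. This gives (a) in the finite model, with $P$ supported on paths of cost zero. Every vertex lies on such a path.

Define recursively, for $y\in V_j$,

$$w^-(y)=\min\Big\{0,\ \min_{x\in V_{j-1}}\big(w^+(x)+c(x,y)\big)\Big\},\qquad w^+(y)=w^-(y)+\varphi(y).$$

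Then (b) holds, and $1+w^+(y)$ is the least cost of a path ending at $y$. Hence $-1\le w^+\le w^-\le0$. Along a path of cost zero, the inequalities $w^-(z_a)\le0$, (b) and $w^+(z_b)\ge-1$ must all be equalities. Admissibility for $p$ implies admissibility for $\varphi$, so (c) holds.

Since every vertex lies on a path of cost zero, we also have

$$w^+(x)=\max\Big\{-1,\ \max_{y\in V_{j+1}}\big(w^-(y)-c(x,y)\big)\Big\}\qquad(x\in V_j).$$

The two formulas show that $w^\pm$ are Lipschitz on each $V_j$ for the symmetrized distance, with a constant independent of $V$. Extend them to $S_j$ with the same constant.

Now let the finite measures converge weakly to the $m_j$. Their supports become dense in $S_j$. Along a subsequence, $w^\pm$ converge uniformly and $P$ converges weakly. All the asserted conditions are closed, so they pass to the limit. ∎

### 4.4. The maximum principle

**Proposition 4.3.** *For $P$-almost every loaded path, (3.1) holds at every index $a<j<b$ with $\widehat\Phi_j>0$.*

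*Proof.* Fix $j$. By (L3), only the case $\varphi(z_j)=0$ needs an argument.

Call $(x,z,y)\in S_{j-1}\times S_j\times S_{j+1}$ *critical* if $\varphi(z)=0$ and both $(x,z)$ and $(z,y)$ are tight. Let $A,Z,B$ be the three projections of the compact set of critical triples. We may assume that this set is nonempty.

Put $U^\pm=u+\kappa^2w^\pm$. For any triple in $S_{j-1}\times S_j\times S_{j+1}$, property (b) and $\varphi\le0$ give

$$U^-(y)-U^+(x)\le d(x,z)+d(z,y), \tag{4.2}$$

with equality exactly when the triple is critical. A geodesic from $x$ to $y$ meets $\{u=t_j\}\subset S_j$. Hence $U^-(y)-U^+(x)\le d(x,y)$ on $S_{j-1}\times S_{j+1}$.

Define the 1-Lipschitz function

$$\psi=\min_{x\in S_{j-1}}\big(U^+(x)+d(x,\cdot)\big).$$

Then $\psi\ge u-\kappa^2$ everywhere, $\psi\le U^+$ on $S_{j-1}$, and $\psi\ge U^-$ on $S_{j+1}$. For a critical triple,

$$d(x,y)\le d(x,z)+d(z,y)=U^-(y)-U^+(x)\le\psi(y)-\psi(x)\le d(x,y).$$

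So $\psi=U^+$ on $A$, $\psi=U^-$ on $B$, and the ends of each critical triple are $\psi$-ordered. In particular, $A$ and $B$ lie in the slabs required by Lemma 3.2 for the function $\psi-t_j$.

We claim that

$$[A,B]\subset Z\cap\{|u-t_j|<\kappa\}. \tag{4.3}$$

Let $z\in[A,B]$ lie between $x\in A$ and $y\in B$ in the $\psi$-order. Then

$$u(z)-\kappa^2\le\psi(z)=\psi(y)-d(z,y)\le u(y)-d(z,y)\le u(z).$$

So $|u(z)-t_j|<\kappa$, and $z\in S_j$. Also $U^-(y)-U^+(x)=\psi(y)-\psi(x)=d(x,z)+d(z,y)$. This is equality in (4.2), so $z\in Z$. The claim follows.

Let $\Omega$ be the set of loaded paths with $a\le j\le b$ and $z_j\in Z$. Send each of them to $(z_{j-1},z_{j+1},h_{j-1},h_{j+1})$. If $j=a$ or $j=b$, supply the missing neighbour by a Borel choice that makes the triple critical; its mass is zero. By (a), the image of $P|_\Omega$ satisfies (3.4). Now Lemma 3.2, (4.3), (a) and (L1) give

$$\Lambda\int_\Omega M(h_{j-1},h_{j+1})\,dP\le m_j(Z)=\int_\Omega h_j\,dP\le\lambda\int_\Omega M(h_{j-1},h_{j+1})\,dP .$$

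Since $\Lambda>\lambda$, we get $\widehat h_j=0$ almost everywhere on $\Omega$, so (3.1) holds there. By (c), almost every path with $a<j<b$ and $\varphi(z_j)=0$ belongs to $\Omega$. ∎

### 4.5. The flux at the ends

Define $w=w^+$ on $S\cap\{g\le0\}$ and $w=w^-$ on $S\cap\{g>0\}$. Put $W=2w+1$, which takes values in $[-1,1]$.

**Lemma 4.4.** *If $x\preceq y$ lie in different sets $S_j$, then $W(y)\le W(x)$. Moreover,*

$$\int(\Phi_{a-1}+\Phi_b)\,dP\le\sum_j\int(gW+2\varepsilon)\,dm_j. \tag{4.4}$$

*Proof.* A geodesic from $x$ to $y$ meets all the intermediate sets $S_j$, and $c$ vanishes between successive points on it. The first claim follows from (b) and $w^+\le w\le w^-$.

For either sign of $g(z_j)$ we have

$$g(z_j)h_jw(z_j)=\Phi_{j-1}w^-(z_j)-\Phi_jw^+(z_j)+\widehat\Phi_j\varphi(z_j).$$

Sum over $j$ and use (c) and (L2):

$$\sum_jg(z_j)h_jw(z_j)=\Phi_b+\sum_{j=a}^{b-1}\Phi_j\,c(z_j,z_{j+1})+\sum_j\widehat\Phi_j\varphi(z_j)\ \ge\ \Phi_b-n\eta G .$$

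Also $\sum_jg(z_j)h_j=\Phi_{a-1}-\Phi_b$. Hence $\sum_jg(z_j)h_jW(z_j)\ge\Phi_{a-1}+\Phi_b-2\varepsilon$. Integrate and use (a). ∎

## 5. Proof of Theorem A

Carry out Section 4 for every offset $i$, and denote the resulting objects by $P_i,W_i,S^i$. Let $E_i\subset[0,T)$ be the union of the intervals $[t_j-\kappa,t_j+\kappa)$ for that offset. All these objects depend on $n$.

We first show that the flux at the ends tends to zero. This requires a weak regularity statement, whose proof is in the spirit of [BC].

**Lemma 5.1.** *There is a finite measure $O$ on $u$-rays such that $|f|m$ is absolutely continuous with respect to the finite measure $\int\gamma_\#(ds)\,dO(\gamma)$.*

*Proof.* Consider all finite measures of this form that are absolutely continuous with respect to $m$. By taking countable combinations, we find one whose density is positive on a set of maximal $|f|m$-measure. It therefore suffices to show that every Borel set $E$ with $\int_E|f|\,dm>0$ is charged by some measure of this class. By symmetry, assume that $f<0$ on $E$.

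An ordered coupling of $f_-m$ and $f_+m$ satisfies $u(x)<u(y)$ almost everywhere. So it has a nonzero restriction on which $x\in E$, $f(x)$ is bounded, and

$$s_*-\theta_0\le u(x)\le s_*-\theta,\qquad u(y)\ge s_*$$

for some $s_*\in\mathbb R$ and $\theta>0$. Normalize this restriction, stop its geodesics at level $s_*$, and apply Lemma 2.2 to $\psi=u-s_*$.

The laws of $\gamma(e^{-\tau}r)$ are absolutely continuous, and hence so is the expectation of $\gamma_\#(ds)$. As $\tau\to0$, these laws converge weakly to the first marginal, with uniformly bounded densities and supports in a fixed compact set. Their mass on $E$ therefore tends to 1. So the expectation of $\gamma_\#(ds)$ charges $E$. ∎

**Lemma 5.2.** $\ \sum_i\int(\Phi_{a-1}+\Phi_b)\,dP_i\to0$ *as* $n\to\infty$.

*Proof.* By (4.4) and $\|g-f\|_1\le\varepsilon$, it suffices to prove

$$\limsup_{n\to\infty}\sum_i\int_{\{u\in E_i\}}fW_i\,dm\le0. \tag{5.1}$$

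Define

$$\overline W_i(x)=\sup\big(\{-1\}\cup\{W_i(y):y\in S^i,\ x\preceq y\}\big).$$

This function is universally measurable and nonincreasing for $\preceq$. By (4.1), $\int f\overline W_i\,dm\le0$. By Lemma 4.4,

$$\overline W_i(x')\le W_i(x)\le\overline W_i(x)\qquad\text{if }x\in S^i,\ x\preceq x',\ u(x')\ge u(x)+\varepsilon. \tag{5.2}$$

For a ray $\gamma:I\to X$ and $H\in L^1(I)$, put

$$\Delta_n(\gamma,H)=\sum_i\int_IH(s)\Big[\mathbf 1_{E_i}(s)W_i(\gamma(s))-\frac1L\mathbf 1_{[0,T)}(s)\overline W_i(\gamma(s))\Big]ds .$$

Clearly $|\Delta_n(\gamma,H)|\le2\|H\|_1$.

Suppose that $H$ is Lipschitz with compact support in the interior of $I$, and that $n$ is large. Consider an interval $[j\varepsilon,(j+1)\varepsilon)\subset[0,T)$ meeting the support of $H$. On it, the measures $\mathbf 1_{E_i}ds$ and $ds/L$ both have mass $\varepsilon/L$. By (5.2), the values there of both $W_i\circ\gamma$ and $\overline W_i\circ\gamma$ lie between $\overline W_i(\gamma((j+2)\varepsilon))$ and $\overline W_i(\gamma(j\varepsilon))$. By monotonicity, the sum over $j$ of these gaps is at most 4. Hence

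$$|\Delta_n(\gamma,H)|\le\varepsilon\big(4\|H\|_\infty+\|H'\|_1\big).$$

By density, $\Delta_n(\gamma,H)\to0$ for every $H\in L^1(I)$.

Let $F$ be the density of $fm$ with respect to the measure in Lemma 5.1. Then

$$\sum_i\int_{\{u\in E_i\}}fW_i\,dm-\frac1L\sum_i\int f\overline W_i\,dm=\int\Delta_n(\gamma,F\circ\gamma)\,dO(\gamma).$$

The right side tends to zero by dominated convergence. This proves (5.1). ∎

**Discrete needles.** Cut each loaded path between $z_j$ and $z_{j+1}$ whenever $\Phi_j=0$. Discard pieces of zero mass. Regard each remaining piece as the probability measure proportional to $\sum h_j\delta_{z_j}$, and weight it by its mass. Summing over offsets gives a measure $Q_n$ on the compact space of probability measures on $\{u\le T\}$, with

$$\int\nu\,dQ_n(\nu)=m|_Y .$$

The pieces have three properties.

- They satisfy (3.1) at all interior indices, by Proposition 4.3.
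- Consecutive vertices are tight, so $c(z_j,z_{j+1})\le1$. Hence $d(z_j,z_l)\le u(z_l)-u(z_j)+n\kappa^2$ for $j\le l$. Note that $n\kappa^2\to0$.
- Let $\chi:\mathbb R\to[-1,1]$ be continuous and nondecreasing. On a piece with indices $a',\dots,b'$, summation by parts gives $\sum_j\chi(u(z_j))g(z_j)h_j\ge-\Phi_{a'-1}-\Phi_{b'}$.

The flux vanishes at the cuts. So the last property, Lemma 5.2 and $\|g-f\|_1\to0$ give

$$\int\Big(\int\chi(u)f\,d\nu\Big)_-dQ_n(\nu)\to0. \tag{5.3}$$

Pass to a subsequence with $Q_n\to Q$ weakly. Then $\int\nu\,dQ=m|_Y$.

**The flux conditions.** Replacing $f$ by a continuous $\tilde f$ changes the left side of (5.3) by at most $\|f-\tilde f\|_{L^1(m)}$. The same is true with $Q$ in place of $Q_n$. For continuous $\tilde f$, the expression is continuous under weak convergence of $Q_n$. Hence $\int\chi(u)f\,d\nu\ge0$ for $Q$-almost every $\nu$.

Apply this to $\chi=\pm1$ and to countably many approximations of indicators of half-lines. For $Q$-almost every $\nu$ we obtain

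$$\int f\,d\nu=0,\qquad\int_{\{u>s\}}f\,d\nu\ge0\quad\text{for all }s. \tag{5.4}$$

**The limit needles.** Every $\nu\in\operatorname{supp}Q$ is a weak limit of discrete needles $\nu_n$. By the second property, $\operatorname{supp}\nu$ is totally ordered by $\preceq$. In particular, $u$ is injective on it.

If the lengths of the grid intervals $[t_{a'},t_{b'}]$ of $\nu_n$ tend to zero, then $\nu$ is a Dirac mass. Otherwise we may assume that these intervals converge to a nondegenerate interval $I$. Let $y_n$ be the interpolants from (3.2), normalized by $\max y_n=1$.

The $y_n$ are nonnegative and satisfy $y_n''\le|k|$. A subsequence therefore converges locally uniformly in the interior of $I$. The same bound keeps $y_n\ge\frac14$ on an interval of fixed length next to its maximum point, so the limit $y$ is nonzero. Since $k\to K/(N-1)$, it satisfies $y''+\frac K{N-1}y\le0$. Hence it is positive in the interior of $I$ and extends continuously to $I$.

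Since $q\to N-1$ and $|u(z_j)-t_j|\le\kappa$, convergence of Riemann sums gives $u_\#\nu=h\,ds$ with $h$ proportional to $y^{N-1}$. The inverse of $u|_{\operatorname{supp}\nu}$ is a $u$-ray $\gamma:I\to X$, and $\nu=\gamma_\#(h\,ds)$.

In both cases (5.4) gives the conditions on $f$ in Theorem A. Finally, add to $Q$ the Dirac masses representing $m|_{X\setminus Y}$, where $f=0$. ∎

## 6. Proof of Theorem B

We use the following known one-dimensional facts. Let $h$ be a CD(K,N) probability density on an interval of length at most $D$.

- If $s$ divides the mass into $v$ and $1-v$, then $h(s)\ge\mathcal I(v)$, where $\mathcal I=\mathcal I_{K,N,D}$ ([Mi]; see [CM1] for nonsmooth $h$).
- If $G$ is Lipschitz and $\int|G|^{p-2}G\,h=0$, then $\lambda^{1,p}_{K,N,D}\int|G|^ph\le\int|G'|^ph$ [CM2].
- The weighted interval is a CD(K,N) space [S, CM2].

If $K>0$, the model space is $[0,D_*]$ with probability density $h_*$ proportional to $\sin_{K/(N-1)}^{N-1}$. It satisfies the inequalities in (iii) [CM2]. Its distribution function $F$ satisfies $\mathcal I_{K,N,D_*}\circ F=h_*$ [Mi].

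Along a needle we write $g$ for $g\circ\gamma$. Then $(g')_-\le|\nabla^-g|$ almost everywhere, and integration by parts gives

$$\int fg\,d\nu=\int\Phi\,g'\,ds. \tag{6.1}$$

**Lemma 6.1.** *Let $a:X\to[0,1]$ be Borel with $v=\int a\,dm\in(0,1)$, and let $g:X\to[0,1]$ be Lipschitz. Then*

$$\mathcal I(v)\int g\,(a-v)\,dm\le v(1-v)\int_{\{0<g<1\}}|\nabla^-g|\,dm .$$

*Proof.* Apply Theorem A to $f=v-a$. Dirac needles contribute nothing to the left side. On any other needle, let $H$ be the distribution function of $h$. Computing $\Phi$ from each end gives

$$0\le\Phi(s)\le\min\{(1-v)H(s),\ v(1-H(s))\}.$$

Put $\alpha=\Phi(s)/(v(1-v))$. If $\alpha>0$, there is thus a subinterval with mass $\alpha v$ to the left of $s$ and mass $\alpha(1-v)$ to the right. On it, $h/\alpha$ is a CD(K,N) probability density, so $h(s)\ge\alpha\,\mathcal I(v)$. Therefore

$$0\le\mathcal I(v)\,\Phi\le v(1-v)\,h .$$

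By (6.1), $\int g(a-v)\,d\nu=-\int\Phi g'\le\int\Phi\,(g')_-$. Also $g'=0$ almost everywhere on the set where $g\in\{0,1\}$. Combine these facts and integrate with respect to $Q$. ∎

**Proof of (i).** Let $v=m(A)\in(0,1)$. Apply Lemma 6.1 to $a=\mathbf 1_A$ and $g=(1-d(A,\cdot)/r)_+$. Since $|\nabla^-g|\le1/r$ and $\int g(a-v)\,dm\ge v(1-m(A^r))$, we get

$$\frac{m(A^r)-m(A)}r\ge\mathcal I(v)\,\frac{1-m(A^r)}{1-v}.$$

Let $r\downarrow0$. If $m(A^r)$ does not tend to $v$, then $m^+(A)=\infty$. Otherwise the right side tends to $\mathcal I(v)$. ∎

**Proof of (ii).** Apply Theorem A to $f=-|g|^{p-2}g$. On Dirac needles $g=0$. On any other needle, choose $G$ with $G'=-(g')_-$ and $\int|G|^{p-2}G\,h=0$. By (6.1) and $\Phi\ge0$,

$$\int|g|^pd\nu=-\int\Phi g'\le-\int\Phi G'=\int|g|^{p-2}g\,G\,d\nu\le\|g\|_{L^p(\nu)}^{p-1}\|G\|_{L^p(\nu)}.$$

Hence $\lambda^{1,p}_{K,N,D}\int|g|^pd\nu\le\int|G'|^ph\le\int|\nabla^-g|^pd\nu$. Integrate with respect to $Q$. ∎

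**Proof of (iii).** By Lemma 3.3 we may take $D=D_*$. Let $g^*$ be the nonincreasing function on the model space with the same distribution as $g$. It is continuous, because $g_\#m$ has connected support. It suffices to prove the Pólya–Szegő inequality

$$\int|(g^*)'|^2h_*\le\int|\nabla^-g|^2dm. \tag{6.2}$$

Put $E(x)=\int_{\{g>g^*(x)\}}|\nabla^-g|^2dm$, a nondecreasing function. Let $0<x<y<D_*$, and suppose that $t:=g^*(x)>s:=g^*(y)$. Choose $a$ with $\mathbf 1_{\{g>t\}}\le a\le\mathbf 1_{\{g\ge t\}}$ and $\int a\,dm=F(x)$. Lemma 6.1, applied to $[(g-s)/(t-s)]_0^1$, gives

$$(t-s)\,h_*(x)\,\frac{1-F(y)}{1-F(x)}\le\int_{\{s<g<t\}}|\nabla^-g|\,dm\le\big(F(y)-F(x)\big)^{1/2}\big(E(y)-E(x)\big)^{1/2}.$$

The middle term is also at most $\|\nabla^-g\|_\infty(F(y)-F(x))$. So $g^*$ is locally Lipschitz with bounded derivative, and hence Lipschitz. Dividing by $y-x$ and letting $y\downarrow x$ gives $|(g^*)'|^2h_*\le E'$ almost everywhere. Integration yields (6.2). ∎

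**Proof of (iv).** Apply Theorem A to $f=\mathbf 1_{A_1}/m(A_1)-\mathbf 1_{A_0}/m(A_0)$. Almost every needle satisfies $\nu(A_0)=\beta(\nu)m(A_0)$ and $\nu(A_1)=\beta(\nu)m(A_1)$ for a common factor $\beta(\nu)$, and $\int\beta\,dQ=1$.

Consider a non-Dirac needle with $\beta>0$. The condition $\Phi\ge0$ says that the monotone transport from the normalized restriction of $\nu$ to $A_0$ to its normalized restriction to $A_1$ moves forward along $\gamma$. Its $t$-intermediate points therefore lie in $A_t$, and its displacements are values of $d$ on $A_0\times A_1$. The one-dimensional CD(K,N) inequality gives

$$\nu(A_t)\ge\beta(\nu)\Big(\tau^{(1-t)}m(A_0)^{1/N}+\tau^{(t)}m(A_1)^{1/N}\Big)^N .$$

This also holds for a Dirac needle with $\beta>0$. Such a needle lies in $A_0\cap A_1\subset A_t$, and in that case $\tau^{(1-t)}+\tau^{(t)}\le1$. Integrate with respect to $Q$. ∎
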